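# The Plancherel formula for $\mathrm{GL}_r(D)$ relative to an inner involution

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G=\mathrm{GL}_r(D)$, where $D$ is a central division algebra over a non-Archimedean local field $F$ of characteristic not $2$. Let $H$ be the centralizer of a quadratic algebra. Sécherre's theorem tells, by means of root numbers, which cuspidal representations of $G$ occur in $L^2(H\backslash G)$. We determine the whole spectrum of this space and its exact Plancherel measure, for every $D$, in every residual characteristic, and with any unitary twisting character. In characteristic zero and without twist, the discrete spectrum is indexed by the multiplicity-free sums of irreducible symplectic parameters that each satisfy the root number condition of Prasad and Takloo-Bighash.

**Keywords:** Distinguished representation, Formal degree, Plancherel measure, Root number, Symplectic parameter.

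## 1. Introduction

**1.1.** Let $F$ be a non-Archimedean local field of characteristic not $2$, with residual characteristic $p$. Let $D$ be a central division $F$-algebra of reduced degree $d$, and put $G=G_r=\mathrm{GL}_r(D)$. Let $H$ be the centralizer in $G$ of a quadratic étale algebra $K\subset \mathrm M_r(D)$. If $K=F\times F$, we require $H\simeq G_{r/2}\times G_{r/2}$.

Fix a unitary character $\mu$ of $K^\times$ and put $\chi=\mu\circ\mathrm{Nrd}_H$. A representation $\pi$ of $G$ is *distinguished* if $\mathrm{Hom}_H(\pi,\chi)\ne0$. For a symplectic parameter $\phi$, put
$$\mathsf e_K(\phi)=\omega_{K/F}(-1)^{\dim\phi/2}\,\varepsilon(\tfrac12,\phi)\,\varepsilon(\tfrac12,\phi\,\omega_{K/F}).$$
For a field $K$, the following result was conjectured by Prasad and Takloo-Bighash [PTB].

**Theorem 1.1** (see [Ma, Theorem 1.2]). *Assume that $F$ has characteristic $0$ and $\mu=1$. A discrete series representation of $G_r$ is distinguished if and only if its parameter $\phi$ is symplectic and $\mathsf e_K(\phi)=(-1)^r$.*

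**1.2.** For a field $K$, Xue [Xu] proved necessity, and Sécherre [Sé] proved sufficiency for cuspidal representations when $p\neq2$. Suzuki and Xue [SX] reduced the discrete series to the cuspidal case, and Suzuki [Su] treated standard modules. Matringe [Ma] removed the restriction on $p$. See [ALMSY] for $K=F\times F$, and [XY] for results with $\mu\ne1$.

**1.3.** The distinguished discrete series of $G$ form only a part of the discrete spectrum of $H\backslash G$. Our first result describes all of it.

**Theorem 1.2.** *Assume that $F$ has characteristic $0$ and $\mu=1$. Let $\pi$ be any irreducible representation of $G$, with parameter $\phi$.*

1. *The representation $\pi$ embeds in $L^2(H\backslash G)$ if and only if $\phi=\phi_1\oplus\dots\oplus\phi_k$, where the $\phi_i$ are irreducible, symplectic, pairwise non-isomorphic, and satisfy $\mathsf e_K(\phi_i)=(-1)^{\dim\phi_i/d}$.*
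2. *If $K$ is a field, $\pi$ embeds in $C_c^\infty(H\backslash G)$ if and only if, in addition, each $\phi_i$ is the parameter of a cuspidal representation of $G_{\dim\phi_i/d}$.*

Sécherre's criterion is the case where $\pi$ is cuspidal.

**1.4.** Theorem 1.2 follows from a complete Plancherel formula, valid for all $F$ and $\mu$ as in 1.1.

Put $\pi^*=\pi^\vee\otimes(\mu\circ\mathrm{Nrd})$. Let $\mathcal D$ be the set of unitary discrete series of all the groups $G_r$, with Harish-Chandra's Plancherel measure $d\tau$. Let $\mathcal D^+$ be the subset of distinguished ones. Write $\deg(\delta)$ for the formal degree and $m(\sigma,\sigma')$ for Harish-Chandra's function, recalled in 3.1. Haar measures are fixed in 2.2.

We use two kinds of *blocks*, each with an equivariant linear form.

- A representation $\delta\in\mathcal D^+$, with a form $\ell_\delta$ such that
$$\int_{F^\times\backslash H}\langle\delta(h)v,v'\rangle\,\chi(h)^{-1}dh=\ell_\delta(v)\overline{\ell_\delta(v')}.\tag{1.1}$$
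- A product $\tau\times\tau^*$, where $\tau\in\mathcal D$ and $\tau\not\simeq\tau^*$, with the open intertwining period $\lambda_\tau$ of 2.4.

A *datum* is a tuple $x=(\delta_1,\dots,\delta_k;\tau_1,\dots,\tau_s)$ with distinct $\delta_i\in\mathcal D^+$ and with $\tau_j\in\mathcal D$. Let $\sigma_1,\dots,\sigma_{k+s}$ be the representations $\delta_i$ and $\tau_j\times\tau_j^*$, and let $\pi_x$ be their product.

For almost all $x$, the $\delta_i,\tau_j,\tau_j^*$ are pairwise distinct. In that case let $\ell_x$ be the product (see 2.3) of the forms on the blocks, and put
$$\Theta_x(f)=\sum_v\ell_x(\pi_x(f)v)\,\overline{\ell_x(v)},\qquad
w(x)=\prod_i\deg(\delta_i)\prod_jm(\tau_j,\tau_j^*)\prod_{a<b}m(\sigma_a,\sigma_b)^{1/2}.$$
Here $v$ runs over an orthonormal basis of the vectors fixed by a small enough compact open subgroup.

**Theorem 1.3.** *For every Harish-Chandra Schwartz function $f$ on $G$,*
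$$\int_Hf(h)\chi(h)\,dh=\sum_{k,s\ge0}\frac1{k!\,2^s\,s!}\sum_{\delta_1,\dots,\delta_k}\int_{\mathcal D^s}\Theta_x(f)\,w(x)\,d\tau_1\cdots d\tau_s .$$
*The sum and integral are over the data $x$ for which $\pi_x$ is a representation of $G$, and converge absolutely.*

In 8.4 we express the density through the adjoint $\gamma$-factor of the symplectic group, as the conjectures of Sakellaridis and Venkatesh [SV] suggest.

**1.5.** Delorme [De], following [SV], decomposed the $L^2$-space of a $p$-adic symmetric space in terms of relative discrete series, without classifying them. Explicit formulas were obtained by Beuzart-Plessis [BP] for $\mathrm{GL}_n(F)\backslash\mathrm{GL}_n(K)$ and by Duhamel [Du] for $D=F$, $K=F\times F$, $\mu=1$. Both use Whittaker models, which do not exist when $D\neq F$.

Offen [Of1] computed the spherical part of the measure in the unramified case. Kato–Takano [KT2] and Smith [Sm] constructed relatively cuspidal and relatively discrete representations of split general linear groups by induction. I know of no earlier exhaustion result or full density formula for a field $K$ in arbitrary rank.

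**1.6.** We test the spectral measure against functions moving to infinity. This idea is Bernstein's (see [SV, §11]), and is usually applied to directions going to infinity in $H\backslash G$. Here we apply it mainly to directions lying *inside* $H$.

Along such a direction, the integral over $H$ is bounded and can be computed exactly. Boundedness shows that representations with a repeated factor carry no mass (Section 5). The exact value reduces the formula to single blocks (Section 6), up to the constant in a functional equation (Section 7).

Theorem 1.1 is not reproved. It is used only to describe $\mathcal D^+$. When $\mu\ne1$ or $F$ has positive characteristic, Theorem 1.3 holds unconditionally, but we do not translate $\mathcal D^+$ into root numbers.

## 2. Notation

**2.1.** Write $K=F[\kappa]$, where $\kappa^2=\alpha$ is a nonzero integer of $F$. Let $\varpi$ be a uniformizer of $F$, $q$ the size of the residue field, and $\nu=|\mathrm{Nrd}|$.

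Put $r_0=1$ if $K$ is a field and $d$ is even, and $r_0=2$ otherwise. Embed $K$ in $\mathrm M_{r_0}(D)$, with centralizer $C$. For $r_0\mid r$, the diagonal embedding gives $H=H_r=\mathrm{GL}_{r/r_0}(C)$, the fixed group of $\theta=\mathrm{Ad}(\kappa)$.

Let $T(\pi)$ be the space of $(H,\chi)$-coinvariants, whose dual is $\mathrm{Hom}_H(\pi,\chi)$. Put $T(\pi)=0$ if $r_0\nmid r$.

**2.2.** Fix a Haar measure on $D$, and give $D\otimes K=D\oplus D\kappa$ the product measure. This algebra is $\mathrm M_{2/r_0}(C)$, and we give $C$ the measure inducing that one. Matrix spaces over $D$ or $C$ get product measures. Unit groups get the Haar measure that agrees with the additive one at $1$.

Let $P=LU$ be a standard parabolic subgroup, with opposite $\bar P=L\bar U$ and modulus $\delta_P$. On $UL\bar U$ we have $dg=\delta_P(l)^{-1}du\,dl\,d\bar u$, and likewise in $H$. Induction $I_P$ and Jacquet modules are normalized. The inner product on $I_P(\sigma)$ is the integral over $\bar U$.

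**2.3.** Suppose that the block sizes of $L$ are multiples of $r_0$. Then $P$ and $\bar P$ are $\theta$-stable, and
$$\delta_{P\cap H}=\delta_P^{1/2}\quad\text{on }L\cap H.\tag{2.1}$$
Equivariant forms $\ell_i$ on $\sigma_i$ give a form on $\sigma_1\times\dots\times\sigma_t$:
$$(\ell_1\times\dots\times\ell_t)(f)=\int_{\bar U\cap H}(\ell_1\otimes\dots\otimes\ell_t)(f(\bar u))\,d\bar u .$$
By (2.1), this is an integral over the compact space $(P\cap H)\backslash H$. It is equivariant, associative, and nonzero if the $\ell_i$ are.

**2.4.** After a conjugation, fixed once for each $r$, we may write
$$H_{2r}=\left\{\begin{pmatrix}x&\alpha y\\y&x\end{pmatrix}\in G_{2r}\right\}.$$
For $P$ of type $(r,r)$, the set $PH$ is open and $P\cap H$ is the diagonal copy of $G_r$. Let $\langle\cdot\rangle$ be the canonical pairing on $\tau\otimes\tau^*$. We denote by $\lambda_\tau$ the equivariant form on $\tau\times\tau^*$ given on sections supported in $PH$ by
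$$\lambda_\tau(f)=\int_{(P\cap H)\backslash H}\langle f(h)\rangle\,\chi(h)^{-1}dh .$$
For $\tau\not\simeq\tau^*$, it is unique by Corollary 4.3 and exists by Lemma 6.3.

## 3. Preliminaries on tempered representations

**3.1.** We use the following standard facts ([Wa], [DKV], [Ba], [CHH]).

**(T1)** Products of members of $\mathcal D$ are irreducible. Every irreducible tempered representation is such a product, with *factors* unique up to order. We call it *regular* if its factors are pairwise non-isomorphic. Twisting the factors by unitary unramified characters gives a *family*, in which the regular members are dense.

**(T2)** The standard operators $M(\sigma,\sigma'):\sigma\times\sigma'\to\sigma'\times\sigma$ satisfy
$$M(\sigma',\sigma)M(\sigma,\sigma')=m(\sigma,\sigma')^{-1}.$$
The function $m$ is symmetric and multiplicative in each variable, and $m(\sigma^*,\sigma'^*)=m(\sigma,\sigma')$. If $\sigma,\sigma'$ are tempered with no common factor, then $M$ is holomorphic, $0<m<\infty$, and $m^{1/2}M$ is unitary. For $\delta\in\mathcal D$, the operator $M(\delta\nu^z,\delta\nu^{-z})$ has a simple pole at $0$ with scalar residue, and $m$ has a double zero there.

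**(T3)** Let $\pi$ be tempered, and let $r^w_P(\pi)$ be the part of its Jacquet module with unitary central exponents. If $\pi$ is regular, this is the direct sum of the irreducible tempered $\sigma$ with $I_P(\sigma)\simeq\pi$, each taken once.

**(T4)** Put $G^0=\mathrm{GL}_r(\mathcal O_D)$ and $\Delta(g)=\mathrm{vol}(G^0gG^0)^{-1/2}$. Let $|g|\geq1$ be the logarithmic norm. For a compact open subgroup $J$ with idempotent $e_J$, there is an $N$ such that
$$\|\pi(e_Jge_J)\|\ll\Delta(g)|g|^N,$$
uniformly in tempered $\pi$. The Schwartz space $\mathcal C(G,J)$ consists of the $J$-bi-invariant functions that are $O(\Delta(g)|g|^{-N})$ for every $N$. Smooth functions on the tempered dual act on it by multiplying Fourier transforms.

The Cartan decomposition also gives
$$\Delta(l)\ll\delta_P(l)^{1/2}\Delta_L(l),\qquad l\in L.\tag{3.1}$$

**3.2.** Let $J=J_UJ_LJ_{\bar U}$ be a principal congruence subgroup. Call $l\in L$ *positive* if $lJ_Ul^{-1}\subset J_U$ and $l^{-1}J_{\bar U}l\subset J_{\bar U}$. For a $J_L$-bi-invariant function $\varphi$ with compact positive support, put
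$$t(\varphi)=e_{J_U}*\delta_P^{-1/2}\varphi*e_{J_{\bar U}}=e_J*\delta_P^{-1/2}\varphi*e_J .$$

Fix a central element $a$ of $L$ that strictly contracts $U$. Write $\varphi a^n$ for the translate of $\varphi$ by $a^n$. For $\varphi\in\mathcal C(L,J_L)$, let $\varphi_n$ be its truncation to $|l|\le\epsilon n$. We take $\epsilon>0$ so small that $la^{\lfloor n/2\rfloor}$ is positive for these $l$.

Let $\sigma$ be unitary and $v\in\sigma^{J_L}$. Define two sections:

- $\iota v\in I_{\bar P}(\sigma)^J$ is supported on $\bar PJ$, with value $v/\mathrm{vol}(J_U)$ at $1$;
- $\iota'v\in I_P(\sigma)^J$ is supported on $PJ$, with value $v/\mathrm{vol}(J_{\bar U})$ at $1$.

The adjoints of $\iota$ and $\iota'$ are evaluation at $1$. Let $A:I_{\bar P}(\sigma)\to I_P(\sigma)$ be the standard operator.

**Proposition 3.1.** *For $\pi$ irreducible tempered, there are linear maps $R_\pi:\mathcal C(L,J_L)\to\mathrm{End}(\pi^J)$ with the following properties.*

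1. *$R_\pi(\varphi)$ is bounded in $\pi$ and continuous in families.*
2. *$\sup_\pi\|\pi(t(\varphi_na^n))-R_\pi(\varphi a^n)\|\to0$ as $n\to\infty$.*
3. *If $\pi$ is regular, then*
$$R_\pi(\varphi)=\sum_\sigma A\,\iota\,\sigma(\varphi)\,\iota'^{*},$$
*where $\sigma$ runs over the summands in (T3), and $I_P(\sigma)$ is identified isometrically with $\pi$.*

*Proof.* Put $e=e_{J_L}$ and $S=\pi(t(ea))$. By Jacquet's lemma [Ca, §4.1], $\pi^J$ maps onto the $J_L$-invariants of the Jacquet module. This map intertwines $t(\varphi)$ with $\varphi$, and $S$ is nilpotent on its kernel. The operators $\pi(t(\varphi))$ commute with $S$.

The eigenvalues of $S$ have modulus at most $1$, and these moduli lie in a finite set independent of $\pi$. Let $E$ be the spectral projector for the eigenvalues of modulus $1$. Its image is identified with $r_P^w(\pi)^{J_L}$. For compactly supported $\varphi$, let $R_\pi(\varphi)$ be the action of $\varphi$ on this image, extended by $0$ on $\ker E$.

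Both $\dim\pi^J$ and $\|S\|$ are bounded. So there are $c<1$ and $N$ such that, uniformly in $\pi$,
$$\|S^n(1-E)\|\ll c^n\quad(n\ge0),\qquad\|(S|_{\mathrm{Im}E})^nE\|\ll(1+|n|)^N\quad(n\in\mathbb Z).$$
Given $l$, let $k\ll|l|$ be the least integer $k\geq0$ such that $la^k$ is positive. By (T4) and (3.1), $\|\pi(t(ela^ke))\|\ll\Delta_L(l)|l|^N$. After enlarging $N$, we obtain
$$\|R_\pi(ela^ne)\|\ll\Delta_L(l)(|l|+n)^N\qquad(n\geq0),$$
$$\|\pi(t(ela^ne))-R_\pi(ela^ne)\|\ll\Delta_L(l)|l|^Nc^{n/2}\qquad(|l|\le\epsilon n).$$
Integrating these bounds against $|\varphi|$ extends $R_\pi$ to $\mathcal C(L,J_L)$ and proves (2). It also proves (1), since $S$ and $E$ vary continuously.

For (3), the map $\iota'^*$ intertwines $t(\varphi)$ with $\sigma(\varphi)$ by Frobenius reciprocity. The adjoint of the same statement for $\bar P$ says that $\iota$ intertwines $\sigma(\varphi)$ with $t(\varphi)$. Finally,
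$$\iota'^*A\iota v=\int_U\iota v(u)\,du=v.$$
Hence $A\iota\iota'^*$ is the projector on the summand $\sigma^{J_L}$ of $\mathrm{Im}\,E$. ∎

## 4. Distinguished tempered representations

**4.1.** We recall the geometric lemma ([Of2, §4]; see [Ch] and [MOY, §4] for these pairs).

Let $\pi_j$ be a representation of $G_{r_j}$. The restriction of $\pi_1\times\dots\times\pi_t$ to $H$ is filtered by the $H$-orbits on $P\backslash G$, with the open orbit giving a subrepresentation. An orbit is given by a symmetric matrix $(r_{jk})$ of nonnegative integers with row sums $r_j$, together with a $K$-structure on each $D^{r_{jj}}$. If $K=F\times F$, let $t_j$ be the difference between the dimensions of the two eigenspaces in $D^{r_{jj}}$; then $\sum t_j=0$. If $K$ is a field, put $t_j=0$.

To compute the coinvariants of a graded piece, take the Jacquet module of each $\pi_j$ of type $(r_{j1},\dots,r_{jt})$. Then take coinvariants under the centralizers of $K$ in the $G_{r_{jj}}$ and under the diagonals of the $G_{r_{jk}}\times G_{r_{kj}}$. The relevant character is $\chi$ times a modulus character, which is trivial if all $t_j$ vanish.

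The modulus character comes only from the root spaces joining two diagonal blocks. Their $\theta$-fixed parts have $F$-dimension $d^2(r_{jj}r_{kk}+t_jt_k)/2$. Suppose that a constituent $\bigotimes\pi_{jk}$ of the Jacquet module contributes, and that $\varpi$ acts on $\pi_{jk}$ with modulus $|\varpi|^{e_{jk}}$. Then
$$e_{jk}+e_{kj}=0\quad(j\ne k),\qquad\sum_{j\le i}e_{jj}=-\frac{d^2}2(t_1+\dots+t_i)^2.\tag{4.1}$$

**Lemma 4.1.** *Let $\delta_1,\dots,\delta_t\in\mathcal D$. The orbits contributing to $T(\delta_1\times\dots\times\delta_t)$ correspond to involutions $w$ such that $\delta_{w(j)}\simeq\delta_j^*$ whenever $w(j)\ne j$. The graded piece attached to $w$ has coinvariants $\bigotimes_{w(j)=j}T(\delta_j)$.*

*Proof.* Each row of $(e_{jk})$ has sum $0$. By Casselman's criterion, $\sum_{k\le i}e_{jk}\ge0$, and the inequality is strict if $0<\sum_{k\le i}r_{jk}<r_j$. By (4.1),
$$\sum_j\sum_{k\le i}e_{jk}=2\sum_{k\le i}e_{kk}=-d^2(t_1+\dots+t_i)^2 .$$
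So all $t_j$ vanish, and each row of $(r_{jk})$ has a single nonzero entry. ∎

**4.2.** For $\mu=1$, multiplicity one is known ([BM], [ALMSY]). We need it with a twist. The proof uses the family $\delta\nu^z\times\delta\nu^{-z}$, which is also central in [Ma].

**Lemma 4.2.** *If $\delta\in\mathcal D^+$, then $\delta\simeq\delta^*$, and both $T(\delta)$ and $T(\delta\times\delta)$ have dimension $1$.*

*Proof.* Consider $\delta\nu^z\times\delta\nu^{-z}$ over $\mathbb C[[z]]$. Rescale the standard operator to equal $1$ at $z=0$, using (T2), and compose it with $z\mapsto-z$. This gives a $G$-endomorphism $s$ with $sz=-zs$ and $s\equiv1\bmod z$.

The operator $\partial=(2z)^{-1}(1-s)$ commutes with $z^2$ and satisfies $\partial z+z\partial=1$. Let $Y$ be the reduction of the family modulo $z^2$. Then $\ker z=\mathrm{Im}\,z$ on $T(Y)$, so
$$T(\delta\times\delta)=T(Y)/zT(Y)\simeq zT(Y).$$

By the proof of Lemma 4.1, only two orbits can contribute to $T(Y)$. The closed one gives the quotient $T(\delta)\otimes T(\delta)$, on which $z$ vanishes because of the action of the centre of the first block. So $zT(Y)$ lies in the image of the open orbit. That image is a cyclic $\mathbb C[z]/(z^2)$-module, and is zero unless $\delta\simeq\delta^*$. Since $z$ kills $zT(Y)$, we get
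$$1\le(\dim T(\delta))^2\le\dim zT(Y)\le1,$$
and $\delta\simeq\delta^*$. ∎

The two lemmas give the following.

**Corollary 4.3.** *An irreducible distinguished tempered representation $\pi$ is of the form $\pi_x$ for a datum $x$; in particular $\pi\simeq\pi^*$. If $\pi$ is regular, then $\dim T(\pi)=1$. If $\tau\not\simeq\tau^*$, an equivariant form on $\tau\times\tau^*$ is determined by its restriction to the open orbit.*

## 5. The spectral measure

**5.1.** Put $\Lambda(f)=\int_Hf(h)\chi(h)\,dh$.

**Lemma 5.1.** *We have $\mathrm{vol}_H(H\cap G^0gG^0)\ll\Delta(g)^{-1}$. Consequently $\Lambda$ is continuous on $\mathcal C(G,J)$, and for $f_1,f_2\in C_c^\infty(G)$,*
$$|\Lambda(f_1*g*f_2)|\ll\Delta(g).$$

*Proof.* Use the Cartan decomposition of $H$. Each $G^0$-double coset meets boundedly many Cartan double cosets of $H$. It therefore suffices to bound the volume of the Cartan double coset of a diagonal element $h\in H$ by a multiple of $\Delta(h)^{-1}$.

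For a field $K$, this follows from (2.1) for a minimal parabolic subgroup of $H$. For $H=G_k\times G_k$, it is the inequality
$$\sum_{i<j}|x_i-x_j|+\sum_{i<j}|y_i-y_j|\le\sum_{i,j}|x_i-y_j|$$
for the valuations $x_i,y_j$ of the entries of $h$. To prove it, count the pairs separated by a threshold. If $u$ of the $x_i$ and $u'$ of the $y_j$ lie above it, the count on the right exceeds that on the left by $(u-u')^2$. Now integrate over the threshold.

The continuity of $\Lambda$ follows. Finally, $f_1*g*f_2$ is $O(\Delta(g)^2)$ and is supported on boundedly many double cosets, on which $\Delta\asymp\Delta(g)$. ∎

By [CHH], the last bound shows that $L^2(H\backslash G,\chi)$ is tempered. Its abstract Plancherel decomposition [Be] gives a positive measure $\mathfrak p$, carried by the distinguished tempered representations, such that
$$\Lambda(f)=\int\mathrm{tr}(\pi(f)Q_\pi)\,d\mathfrak p(\pi).\tag{5.1}$$
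Here $f$ is $J$-bi-invariant. The operator $Q_\pi\ge0$ represents on $\pi^J$ a nonzero Hermitian form $\sum_i|\ell_i|^2$ on $\pi$, with $\ell_i\in\mathrm{Hom}_H(\pi,\chi)$. The product $Q_\pi\,d\mathfrak p$ is unique.

Since $\int\mathrm{tr}\,Q_\pi\,d\mathfrak p=\Lambda(e_J)$ is finite, (5.1) extends to $\mathcal C(G,J)$. For the same reason, Proposition 3.1(2) may be applied under this integral.

**5.2.** The bound of Lemma 5.1 has no logarithmic factor. This excludes repeated factors from the spectrum.

**Proposition 5.2.** *The non-regular representations form a $\mathfrak p$-null set.*

*Proof.* Let $\pi_0\simeq\pi_0^*$ be tempered, with a factor $\tau_1$ of multiplicity $k\ge2$. If $\tau_1\simeq\tau_1^*$, put $e=1$. Otherwise put $e=2$ and $\tau_2=\tau_1^*$. Write
$$\pi_0=I_P(\sigma_0),\qquad\sigma_0=(\tau_1\times\dots\times\tau_e)\otimes\sigma',$$
with $P$ maximal. Take $a=(\varpi,1)$, and take $J$ with $\sigma_0^{J_L}\neq0$.

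Let $\mathcal U$ be a small neighbourhood of $\sigma_0$ in the tempered dual of $L$. Put $\varphi=\zeta e_{J_L}$, where $\zeta$ is a smooth multiplier supported in $\mathcal U$. By Proposition 3.1(3) and continuity, only $\pi\in I_P(\mathcal U)$ will contribute below.

For $\sigma\in\mathcal U$, let $b_i(\sigma)$ be the scalar by which $\varpi$ acts on the factor near $\tau_i$ of the first block of $\sigma$. Then $\sigma(a)=\prod_ib_i(\sigma)$. A representation $\pi\in I_P(\mathcal U)$ has $k$ factors near $\tau_i$. Let $y_{i1},\dots,y_{ik}$ be the corresponding scalars.

Let $h_n$ denote the complete symmetric polynomial of degree $n$. Newton's interpolation formula for $b_i^n$ at the nodes $y_{ij}$ gives
$$R_\pi(\varphi a^n)=\sum_{0\le m_1,\dots,m_e<k}\ \prod_ih_{n-m_i}(y_{i1},\dots,y_{i,m_i+1})\cdot R_\pi\Big(\varphi\prod_i\prod_{j\le m_i}(b_i-y_{ij})\Big).\tag{5.2}$$
This holds for regular $\pi$ by Proposition 3.1(3), hence for all $\pi$ by continuity. The operators on the right are uniformly bounded.

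Let $N_\pi$ be the operator on the right with all $m_i=k-1$. Let $\sigma$ be the inducing representation whose first block consists of the $k$-th factors. For regular $\pi$,
$$N_\pi=\zeta(\sigma)\prod_i\prod_{j<k}(y_{ik}-y_{ij})\cdot A\iota\iota'^* .$$
By (T2), $A$ is a unitary operator times a scalar of size $\asymp\prod_i\prod_{j<k}|y_{ik}-y_{ij}|^{-1}$. Hence $\|N_\pi\|\asymp|\zeta(\sigma)|$. By continuity this holds for non-regular $\pi$ too.

Let $\mathcal S$ be the set of $\pi\in I_P(\mathcal U)$ such that $\pi\simeq\pi^*$ and $y_{i1}=\dots=y_{ik}$ for each $i$. By self-duality, $y=\prod_iy_{i1}$ is constant on $\mathcal S$.

Divide (5.2) by $\binom n{k-1}^ey^{n-k+1}$. The result is uniformly bounded and tends to $N_\pi$ on $\mathcal S$. It tends to $0$ at the other self-dual $\pi$. Indeed, $h_n(y_1,\dots,y_k)=O(n^{k-2})$ when the $y_j$ have modulus $1$ and are not all equal.

On the other hand, let $f_1,f_2\in C_c^\infty(G)$ be $J$-bi-invariant. Lemma 5.1 and (3.1) give
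$$|\Lambda(f_1*t(\varphi_na^n)*f_2)|\ll\int_L|\varphi|\Delta_L<\infty,$$
uniformly in $n$. By (5.1), Proposition 3.1(2) and dominated convergence,
$$\int_{\mathcal S}\mathrm{tr}\big(\pi(f_1)N_\pi\pi(f_2)Q_\pi\big)\,d\mathfrak p=0 .$$

Replacing $\zeta$ by $\zeta\zeta'$ multiplies the integrand by $\zeta'(\sigma)$, so the integrand vanishes almost everywhere. The Hecke algebra has countable dimension and maps onto $\mathrm{End}(\pi^J)$. Hence $Q_\pi=0$ almost everywhere on $\mathcal S$. As $J$ is arbitrarily small, $\mathfrak p(\mathcal S)=0$.

Finally, consider the space of pairs $(\pi_0,\tau_1)$ with given $k$ and $e$. It is second countable, and each pair has a neighbourhood projecting into such a set $\mathcal S$. So countably many of these sets cover the non-regular self-dual representations. ∎

By Corollary 4.3, $Q_\pi$ now comes from a single form almost everywhere. Once this form is specified, $\mathfrak p$ is determined.

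## 6. The two basic cases

**6.1.** We first treat a discrete series. The square-integrability argument is that of Kato–Takano [KT1]; see also [Zh].

**Proposition 6.1.** *For $\delta\in\mathcal D^+$, there is a nonzero form $\ell_\delta$ satisfying (1.1). With respect to it, $\mathfrak p(\{\delta\})=\deg(\delta)$.*

*Proof.* The integral $B(v,v')$ in (1.1) converges by Lemma 5.1. Let $f$ be a Schwartz function with Fourier transform supported near $\delta$. Harish-Chandra's inversion formula gives
$$\int_{F^\times}f(zg)\chi(z)\,dz=\deg(\delta)\,\mathrm{tr}(\delta(g^{-1})\delta(f)).$$
Hence $\Lambda(f)=\deg(\delta)\sum_vB(\delta(f)v,v)$. In view of (5.1) and Lemma 4.2, it remains to show that $\delta$ embeds in $L^2(H\backslash G,\chi)$.

Let $\ell\neq0$ be an equivariant form and $v\in\delta^J$. By [BO], $G=\bigcup_SHS\Omega$, where $\Omega$ is compact and $S$ runs over finitely many split tori on which $\theta$ is inversion.

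Fix a closed chamber of such an $S$. There is a parabolic subgroup $Q$, opposite to $\theta(Q)$, with a compact open subgroup $J_Q$ such that $s^{-1}J_Qs\subset J$ throughout the chamber. As $HQ$ is open, $(\ker\chi)J_Q$ contains a compact open subgroup $J'$ of $G$. On the chamber we therefore have
$$\ell(\delta(s)v)=\ell(\delta(e_{J'})\delta(s)v),$$
which is an ordinary matrix coefficient of $\delta$.

Moreover $\mathrm{vol}(H\backslash HsJ)\ll\mathrm{vol}(J'sJ)$. The square-integrability of $\delta$ thus implies that of $g\mapsto\ell(\delta(g)v)$ on $H\backslash G$. ∎

**6.2.** We next treat a block $\tau\times\tau^*$.

**Proposition 6.2.** *Let $\tau_0\in\mathcal D$ with $\tau_0\not\simeq\tau_0^*$. Near $\tau_0\times\tau_0^*$, and with respect to the forms $\lambda_\tau$, we have $d\mathfrak p=m(\tau,\tau^*)\,d\tau$. In particular, almost every $\tau\times\tau^*$ is distinguished.*

*Proof.* By Corollary 4.3, the distinguished representations near $\tau_0\times\tau_0^*$ have the form $\tau\times\tau^*$, and the open periods exist on them. By symmetry, it suffices to prove the formula with respect to $\lambda_{\tau^*}$.

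Let $P$ have type $(r,r)$. Conjugating by the exchange of the two blocks, we take
$$H=\left\{\begin{pmatrix}x&y\\\alpha y&x\end{pmatrix}\in G_{2r}\right\}.$$
Then $\lambda_{\tau^*}$ becomes the open period $\lambda$ on $I_{\bar P}(\tau\otimes\tau^*)$.

Take $J$ so small that $\chi$ is trivial on $J\cap H$, and write $J_L=J_1\times J_1$. Matching second block columns shows that $J=(J\cap H)(J\cap\bar P)$. Our choice of measures then gives
$$\lambda(\iota v)=\langle v\rangle.\tag{6.1}$$

Put $l_Y=\mathrm{diag}(Y,1)$. The map $(h,Y,\bar u)\mapsto hl_Y\bar u$ is an open embedding with Jacobian $1$ at the identity. In these coordinates the measure on $H\backslash G$ is $\delta_P(l_Y)^{-1}dY\,d\bar u$. With $g=(1-\alpha(Yc)^2)^{-1}$, we have
$$l_Y\begin{pmatrix}1&c\\0&1\end{pmatrix}=\begin{pmatrix}1&Yc\\\alpha Yc&1\end{pmatrix}l_{gY}\begin{pmatrix}1&0\\-\alpha gYcY&1\end{pmatrix}.$$
Suppose that $l_Y$ is positive, that is, $Y$ is integral. This identity and the decomposition of $J$ give
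$$Jl_YJ=(J\cap H)\,l_YJ=(J\cap H)\,l_{J_1YJ_1}\,J_{\bar U}.$$
The image of this set in $H\backslash G$ is a single $J$-orbit, of volume
$$\delta_P(l_Y)^{-1}\,\mathrm{vol}(J_1YJ_1)\,\mathrm{vol}(J_{\bar U}).$$
Distinct double cosets $J_1YJ_1$ give disjoint orbits.

Put $f^\star(g)=\overline{f(g^{-1})}$. Then $\Lambda(f*f^\star)$ is the squared $L^2$-norm on $H\backslash G$ of $g\mapsto\int_Hf(hg)\chi(h)\,dh$. So, for $f=t(\psi\otimes e_{J_1})$ with $\psi$ compactly supported on integral matrices,
$$\Lambda(f*f^\star)=\mathrm{vol}(J_{\bar U})^{-1}\|\psi\|^2_{L^2(G_r)}.\tag{6.2}$$

Now let $\psi\in\mathcal C(G_r,J_1)$ have Fourier transform supported near $\tau_0$. Put $\varphi=\psi\otimes e_{J_1}$ and $a=l_\varpi$. Apply (6.2) to $f=t(\varphi_na^n)$, and let $n\to\infty$.

On the spectral side only $\pi=\tau\times\tau^*$ contributes, through the single summand $\sigma=\tau\otimes\tau^*$ of Proposition 3.1(3). The operator $A$ is $m(\tau,\tau^*)^{-1/2}$ times an isometry, and $\iota'$ is $\mathrm{vol}(J_{\bar U})^{-1/2}$ times an isometry. Using (6.1), we find
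$$\|\psi\|^2_{L^2(G_r)}=\int m(\tau,\tau^*)^{-1}\|\tau(\psi)\|_{\mathrm{HS}}^2\,d\mathfrak p .$$
The left side equals $\int\|\tau(\psi)\|^2_{\mathrm{HS}}\,d\tau$. Varying $\psi$ by multipliers gives the result. ∎

**6.3.** For $\tau\in\mathcal D$, put $Y_z=\tau\nu^z\times\tau^*\nu^{-z}$.

**Lemma 6.3.** *There is a family of equivariant forms $\mathbf l_z$ on $Y_z$, polynomial in $q^{\pm z}$ and nonzero for every $z$. In particular, $\lambda_\tau$ exists whenever $\tau\not\simeq\tau^*$.*

*Proof.* View the family as a representation $Y$ over $\mathcal B=\mathbb C[q^{\pm z}]$. The open orbit contributes a cyclic submodule of $T(Y)$.

Every other orbit has $r_{11}\neq0$. The action of the centre of that block shows that its contribution is killed by a nonzero element of $\mathcal B$. So either $T(Y)$ is killed by such an element, or its quotient by torsion is free of rank one. Proposition 6.2 excludes the first case. This gives a surjection $T(Y)\to\mathcal B$, whose specializations are the $\mathbf l_z$.

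The last assertion follows from Corollary 4.3. ∎

## 7. The functional equation

**7.1.** Let $\sigma,\sigma'$ be blocks with no common factor, with forms $\ell,\ell'$. By Corollary 4.3, there is a scalar $\beta(\sigma,\sigma')$ such that
$$(\ell'\times\ell)\circ M(\sigma,\sigma')=\beta(\sigma,\sigma')\,(\ell\times\ell').$$

**Proposition 7.1.** *We have $|\beta(\sigma,\sigma')|=m(\sigma,\sigma')^{-1/2}$.*

We deduce this from an integration in stages, as in the functional equations of Lapid–Rogawski [LR].

**Lemma 7.2.** *Let $\tau\in\mathcal D$ be a representation of $G_r$. Let $\sigma$ be an irreducible tempered representation of $G_{r'}$ with an equivariant form $\ell\ne0$. Then, as rational functions of $q^z$,*
$$(\ell\times\mathbf l_z)\circ M(Y_z,\sigma)=c(r,r')\,m(\tau^*\nu^{-z},\sigma)^{-1}\,(\mathbf l_z\times\ell),$$
*where $c(r,r')$ is independent of the representations and has modulus $1$.*

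*Proof.* Consider the two forms
$$(\mathbf l_z\times\ell)\circ\big(1\times M(\sigma,\tau^*\nu^{-z})\big),\qquad(\ell\times\mathbf l_z)\circ\big(M(\tau\nu^z,\sigma)\times1\big)\tag{7.1}$$
on $\tau\nu^z\times\sigma\times\tau^*\nu^{-z}$. For generic $z$, only the open orbit contributes, by (4.1). So we may compare the forms on sections supported there, and we may normalize $\mathbf l_z$ as the open period.

Write the underlying space as $V_1\oplus V_3\oplus V_2$, with $V_2=\kappa V_1$ and $V_3$ stable under $K$. The stabilizer in $H$ of the flag $V_1\subset V_1+V_3$ is $S_0=G_r\times H_{r'}$. The stabilizers of $V_1\subset V_1+V_2$ and of $V_3\subset V_3+V_1$ are
$$S_0\ltimes\mathrm{Hom}_{D\otimes K}(V_3,V_1+V_2),\qquad S_0\ltimes\mathrm{Hom}_{D\otimes K}(V_1+V_2,V_3).$$

By projection and restriction, these unipotent groups are identified with $\mathrm{Hom}_D(V_3,V_2)$ and $\mathrm{Hom}_D(V_1,V_3)$. Those are the domains of the two intertwining integrals in (7.1). The remaining components lie in the unipotent radical of the inducing parabolic subgroup.

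Each form in (7.1) is therefore the integral over $S_0\backslash H$ of
$$\chi(h)^{-1}(\langle\cdot\rangle\otimes\ell)(f(h)),$$
up to a nonzero constant independent of the representations. Composing with $1\times M(\tau^*\nu^{-z},\sigma)$ gives the stated identity for some constant $c(r,r')\ne0$.

It remains to find its modulus. Taking for $\sigma$ a product shows that $|c(r,\cdot)|$ is multiplicative. Take $\sigma=\tau'\times\tau'^*$ generic, and apply the identity in both directions. By (T2),
$$|c(r,2r')\,c(r',2r)|=1.$$
Hence $|c(1,2)|=1$, then $|c(1,2r)|=1$, then $|c(r,2)|=1$. Finally $|c(r,r')|^2=|c(r,2)|^{r'}=1$. ∎

**7.2.** *Proof of Proposition 7.1.* Suppose that $\sigma=\tau\times\tau^*$. Take $z=0$ in Lemma 7.2. Since $\sigma'\simeq\sigma'^*$, we have $m(\tau^*,\sigma')^2=m(\sigma,\sigma')$, which gives the result.

Suppose that $\sigma=\delta\in\mathcal D^+$. Take $\tau=\delta$ and $z=0$. By Lemma 4.2, $\mathbf l_0$ is a nonzero multiple of $\ell_\delta\times\ell_\delta$. Factoring $M(\delta\times\delta,\sigma')$ into two exchanges gives $|\beta(\delta,\sigma')|^2=m(\delta,\sigma')^{-1}$. ∎

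## 8. The Plancherel formula

**8.1.** *Proof of Theorem 1.3.* By Corollary 4.3 and Proposition 5.2, it suffices to compute $\mathfrak p$ near a regular $\pi_{x_0}$, with respect to the forms $\ell_x$.

Write $\pi_{x_0}=I_P(\sigma_0)$, where $\sigma_0$ is the tensor product of the blocks. The subgroup $P$ is as in 2.3. Choose a small neighbourhood $\mathcal U$ of $\sigma_0$ on which $I_P$ is injective with regular values. The distinguished members of $I_P(\mathcal U)$ are the $\pi_x=I_P(\sigma_x)$ obtained by varying the $\tau_j$. For all of them, $\sigma_x(a)=\chi(a)$.

For $\varphi$ with compact positive support, $t(\varphi)$ is supported on $J_ULJ_{\bar U}$, where it equals
$$t(\varphi)(ul\bar u)=\frac{\delta_P(l)^{1/2}\varphi(l)}{\mathrm{vol}(J_U)\,\mathrm{vol}(J_{\bar U})}.$$
An element $ul\bar u$ lies in $H$ exactly when $u$, $l$ and $\bar u$ do. Let $\Lambda_L$ be the analogue of $\Lambda$ for $L\cap H\subset L$. By (2.1),
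$$\Lambda(t(\varphi))=c_J\,\Lambda_L(\varphi),\qquad c_J=\frac{\mathrm{vol}(J_U\cap H)}{\mathrm{vol}(J_U)}\cdot\frac{\mathrm{vol}(J_{\bar U}\cap H)}{\mathrm{vol}(J_{\bar U})}.\tag{8.1}$$

Now let $\varphi\in\mathcal C(L,J_L)$ have Fourier transform supported in $\mathcal U$. Apply (8.1) to $\varphi_na^n$, divide by $\chi(a)^n$, and let $n\to\infty$. Proposition 3.1 gives
$$\int\mathrm{tr}\big(A\iota\,\sigma_x(\varphi)\,\iota'^*Q_{\pi_x}\big)\,d\mathfrak p=c_J\,\Lambda_L(\varphi).\tag{8.2}$$

Let $\ell^L_x$ be the tensor product of the forms on the blocks, and $\Theta_x^L$ its relative character. Let $\ell^-_x$ be the form on $I_{\bar P}(\sigma_x)$ obtained by integrating $\ell_x^L$ over $U\cap H$. Factor $A$ into exchanges of blocks. By Proposition 7.1,
$$\ell_x\circ A=\beta(x)\,\ell_x^-,\qquad|\beta(x)|=\prod_{a<b}m(\sigma_a,\sigma_b)^{-1/2}.$$

The forms $\ell_x^-\circ\iota$ and $\ell_x\circ\iota'$ equal $\ell_x^L$ times the first and second factor of $c_J$, respectively. So (8.2) reads
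$$\int\beta(x)\,\Theta_x^L(\varphi)\,d\mathfrak p=\Lambda_L(\varphi).$$

By Propositions 6.1 and 6.2, the right side is
$$\int\Theta_x^L(\varphi)\prod_i\deg(\delta_i)\prod_jm(\tau_j,\tau_j^*)\,d\tau_j .$$
Varying $\varphi$ by multipliers shows that the two measures agree. Since $\mathfrak p$ is positive, we obtain
$$d\mathfrak p=w(x)\,d\tau_1\cdots d\tau_s.$$
Finally, the map $x\mapsto\pi_x$ is $(k!\,2^ss!)$-to-one on regular data. ∎

**8.2.** The support and the atoms of $\mathfrak p$ can now be read off.

**Corollary 8.1.** *The representation $L^2(H\backslash G,\chi)$ is multiplicity free, and its support is the set of all distinguished tempered representations. Its irreducible subrepresentations are the products $\pi_x=\delta_1\times\dots\times\delta_k$ of distinct members of $\mathcal D^+$. For these,*
$$\int_{H\backslash G}|\ell_x(\pi_x(g)v)|^2dg=\frac{\|v\|^2}{\prod_i\deg(\delta_i)\prod_{i<j}m(\delta_i,\delta_j)^{1/2}}.$$

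*Proof.* The density is positive on regular data, so the support is the closed set of all the $\pi_x$. These are exactly the distinguished tempered representations, by Corollary 4.3, Lemma 6.3 and 2.3. The multiplicity is one by Corollary 4.3 and Proposition 5.2. The atoms are the terms with $s=0$, and the last formula restates their masses. ∎

**8.3.** We turn to the compactly supported part.

**Corollary 8.2.** *Let $K$ be a field. An irreducible representation embeds in $C_c^\infty(H\backslash G,\chi)$ if and only if it is a product of distinct distinguished cuspidal representations.*

*Proof.* Let $\pi$ be such a product. In its Bernstein component, the cuspidal supports containing a pair $\rho+\rho^*$ form a Zariski closed set. This set contains the whole continuous spectrum of the component, but not $\pi$.

The component has finitely many other atoms. Their cuspidal supports differ from that of $\pi$, since a tempered representation of $G$ is determined by its cuspidal support. So some element of the Bernstein centre equals $1$ at $\pi$ and vanishes on the rest of the spectrum. It acts as the orthogonal projector onto $\pi$ and preserves the dense subspace $C_c^\infty(H\backslash G,\chi)$. Hence $\pi$ embeds in that subspace.

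Conversely, by Corollary 8.1 we need only consider $\pi=\delta_1\times\dots\times\delta_k$ with distinct $\delta_i\in\mathcal D^+$, not all cuspidal. In the segment notation of [Ta], each $\delta_i$ is attached to a segment centred at $0$. Let $\delta_1=\delta([-c,c]_\rho)$ have $c>0$ maximal, and put $\rho'=\rho\nu_\rho^{-c}$. Both $\rho'$ and $\rho'^*$ occur exactly once in the cuspidal support of $\pi$.

The segment $[-c+1,c]_\rho$ is linked to none of the other segments. Therefore $\pi$ is a quotient of $\rho'\times\sigma\times\rho'^*$, where
$$\sigma=\delta_2\times\dots\times\delta_k\times\delta([-c+1,c-1]_\rho).$$
By 4.1, only the open orbit contributes to this product. On that orbit, the pull-back $\ell$ of the form on $\pi$ is the integral of a nonzero form $\ell_0$ on the inducing space.

Conjugate so that $\theta(P)=\bar P$. Choose $b$ central in $L$, strictly contracting $\bar U$, with $\theta(b)=b^{-1}$. Choose $v$ with $\ell_0(v)\neq0$, and put $f=\iota'v$ for a small $J$.

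The section $b^nf$ is supported on $P\,b^nJ_{\bar U}b^{-n}$, and equals a nonzero multiple of $v$ on $b^nJ_{\bar U}b^{-n}$. For large $n$ the integrand is constant on this shrinking neighbourhood, so $\ell(b^nf)\ne0$. Since $Hb^n$ tends to infinity, this function is not compactly supported. By multiplicity one, $\pi$ has no other embedding. ∎

Theorem 1.2 follows from Theorem 1.1 and Corollaries 8.1 and 8.2.

**8.4.** Assume finally that $F$ has characteristic $0$ and $\mu=1$. For a tempered parameter $V$, let $\Gamma(V)$ be the modulus of the leading Taylor coefficient of $\gamma(z,V,\psi_F)$ at $z=0$, where $\psi_F$ is a fixed additive character. Write $\doteq$ for equality up to a positive constant depending only on $\psi_F$, the Haar measures and the sizes of the blocks. By [Sh], [AP] and [HII],
$$m(\tau,\tau')\doteq\Gamma(\phi_\tau\otimes\phi_{\tau'}^\vee)^2\quad(\tau\not\simeq\tau'),\qquad\deg(\tau)\doteq\Gamma(\phi_\tau\otimes\phi_\tau^\vee).$$
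Moreover $d\tau\doteq\deg(\tau)\,du$ in the local coordinate $\tau\nu^{iu}$.

Let $\phi_x$ be the parameter of a regular $\pi_x$. Expanding its symmetric square along the blocks gives
$$w(x)\prod_jd\tau_j\doteq\prod_i\Gamma(\wedge^2\phi_{\delta_i})\prod_j\Gamma(\wedge^2\phi_{\tau_j})^2\cdot\Gamma(\mathrm{Sym}^2\phi_x)\prod_jdu_j .$$

Rescale each $\ell_\delta$ by $\Gamma(\wedge^2\phi_\delta)^{1/2}$ and each $\lambda_\tau$ by $\Gamma(\wedge^2\phi_\tau)$. The Plancherel density of $H\backslash G$ is then $\doteq\Gamma(\mathrm{Sym}^2\phi_x)$, the adjoint $\gamma$-factor for $\mathrm{Sp}_{rd}(\mathbb C)$.
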